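# The optimal rate of convergence in mean field control with regular nonconvex data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal rate at which the value of an $N$-particle stochastic control problem on $\mathbb T^d$ converges to its mean field limit, when the costs are Lipschitz and semiconcave in $H^{-s}$, $s>d/2+1$. The best known rate was $N^{-1/2}$, which had been conjectured to be optimal. We prove that the optimal rate is $N^{-(2s+2)/(2s+d+4)}$, with no logarithmic correction. For smooth data this gives $N^{-1+\varepsilon}$ for every $\varepsilon>0$, uniformly in the initial condition, with no convexity in the measure and no uniqueness of optimizers. The theorem allows interacting drifts and finitely many controlled leaders. If only the leaders are controlled, the optimal rate is instead $N^{-1/2}$.

## 1. Introduction

### 1.1 The problem

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalized Lebesgue measure. A state is a pair $\xi=(y,m)\in\mathcal X:=\mathbb R^{d_0}\times\mathcal P(\mathbb T^d)$, where $y$ lists the positions of the leaders and $m$ is the distribution of the followers. All data are $2\pi$-periodic in $y$. Set

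$$b(x,\xi)=\int\beta(y,x,x')\,m(dx'),\qquad b_0(\xi)=\int\beta_0(y,x')\,m(dx'),\qquad m^N_{\mathbf x}=\frac1N\sum_{i=1}^N\delta_{x^i}.$$

With independent Brownian motions $B^i$, the particle system is

$$dX^i_t=\big(b(X^i_t,\xi^N_t)+\alpha^i_t\big)dt+\sqrt2\,dB^i_t,\qquad \dot Y_t=b_0(\xi^N_t)+u_t,\qquad \xi^N_t=(Y_t,m^N_{\mathbf X_t}).$$

Its value, starting from $(y,\mathbf x)$ at time $t_0$, is

$$V^N(t_0,y,\mathbf x)=\inf\mathbb E\Big[\int_{t_0}^T\Big(\frac1N\sum_iL(X^i_t,\alpha^i_t)+\ell(u_t)+F(\xi^N_t)\Big)dt+G(\xi^N_T)\Big].$$

The infimum is over all square-integrable controls that are progressively measurable for the joint filtration, with $u_t\in\mathsf U$.

The mean field dynamics are

$$\partial_tm_t=\Delta m_t-\operatorname{div}\big((b(\cdot,\xi_t)+\alpha_t)m_t\big),\qquad \dot y_t=b_0(\xi_t)+u_t.\tag{1.1}$$

The mean field value is

$$U(t_0,\xi_0)=\inf\Big\{\int_{t_0}^T\Big(\int L(x,\alpha_t(x))\,m_t(dx)+\ell(u_t)+F(\xi_t)\Big)dt+G(\xi_T)\Big\},$$

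over deterministic, weakly continuous distributional solutions starting from $\xi_0$, with $u_t\in\mathsf U$ and $\iint|\alpha|^2dm\,dt<\infty$.

Fix $s>d/2+1$ and write $\|(y,m)\|_{-s}^2=|y|^2+\|m\|_{H^{-s}}^2$. We assume:

* **(A1)** $\beta,\beta_0$ are smooth, $\mathsf U\subset\mathbb R^{d_0}$ is compact and nonempty, and $\ell$ is continuous.
* **(A2)** $L(x,a)=\sup_p\{-a\cdot p-H(x,p)\}$, where $H$ is smooth, $c_0I\le D^2_{pp}H\le C_0I$ with $c_0>0$, and $|D_xH|\le C_0(1+|p|)$.
* **(A3)** $F$ and $G$ are $C_0$-Lipschitz and $C_0$-semiconcave on $\mathcal X$ for $\|\cdot\|_{-s}$. Semiconcavity of $F$ means that $F-\frac{C_0}2\|\cdot\|_{-s}^2$ is concave.

The case $d_0=0$, $\beta=0$ is the standard mean field control problem. Imposing $\alpha\equiv0$ gives a periodic version of the sparse control model of Ascione, Castorina and Solombrino [1], which adds noise to the model of [2].

### 1.2 Previous results

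For the sparse model, [1] proves $\Gamma$-convergence within a compact class of feedback controls. For the standard problem, qualitative convergence over all controls is due to Lacker [3]. The following rates are known.

* The rate is $1/N$ if $U$ is smooth (Germain, Pham and Warin [4]). Without convexity $U$ is generally not differentiable. For smooth data the rate $1/N$ then holds locally in an open dense set (Cardaliaguet, Jackson, Mimikos-Stamatopoulos and Souganidis [5]).
* The first global algebraic rate without convexity is due to Cardaliaguet, Daudin, Jackson and Souganidis [6].
* For costs that are merely Lipschitz in the 1-Wasserstein distance, Munoz [7] found the optimal exponents: $1/d$ for $d\ge2$, and $4/7$ for $d=1$.
* Under (A3) with $s>d/2+2$, Daudin, Delarue and Jackson [8, Theorem 2.7] proved $-C/N\le U-V^N\le CN^{-1/2}$. They stated their belief that this is optimal.

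To my knowledge, $N^{-1/2}$ has remained the best global rate, even for $C^\infty$ data.

The finite-dimensional analogue of this problem is vanishing viscosity. There, Chaintron and Daudin [9] and Cirant and Goffi [10] improved $\sqrt\varepsilon$ to $\varepsilon|\log\varepsilon|$ for uniformly convex Hamiltonians. In [9, §1.3] it is observed that the rate in [8] could therefore be better than $N^{-1/2}$, though not better than $N^{-1}\log N$. The question is left open there.

### 1.3 Results

Let

$$\gamma=\frac{2s+2}{2s+d+4}\in\Big(\frac12,1\Big).$$

**Theorem 1.** *Under (A1)–(A3) there is $C$ such that, for all $N,t,y,\mathbf x$,*

$$-\frac CN\le U(t,y,m^N_{\mathbf x})-V^N(t,y,\mathbf x)\le CN^{-\gamma}.$$

**Theorem 2 (optimality).** *Let $d_0=0$, $\beta=0$, $\ell=0$ and $G=0$. Let $H$ satisfy (A2), $H(x,0)=0$ and $D_pH(x,0)=0$, for instance $H=|p|^2/2$. There are $c>0$ and a concave $F$ that is 1-Lipschitz for $\|\cdot\|_{-s}$, both independent of $N$, such that for all large $N$*

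$$\max_{\mathbf x}\big[U(0,m^N_{\mathbf x})-V^N(0,\mathbf x)\big]\ge cN^{-\gamma}.$$

Since $\gamma\to1$ as $s\to\infty$, Theorem 1 has the following consequence.

**Corollary.** *If (A3) holds for every $s$, then $\sup|U-V^N|\le C_\varepsilon N^{-1+\varepsilon}$ for every $\varepsilon>0$.*

This covers all smooth functions of $y$ and of finitely many integrals $\int f\,dm^{\otimes k}$ with smooth $f$. The proof also shows that a feedback $\alpha^i_t=\alpha_t(X^i_t)$ and a deterministic $u$, computed from the limit problem, are $CN^{-\gamma}$-optimal among all centralized strategies.

The gain over $N^{-1/2}$ requires that the noisy agents can be controlled. Let $V^N_{\rm sp}$ and $U_{\rm sp}$ be the values when $\alpha\equiv0$ is imposed and the $L$ term is dropped.

**Theorem 3 (sparse control).** *Under (A1) and (A3), uniformly in the initial condition, $-C/N\le U_{\rm sp}-V^N_{\rm sp}\le CN^{-1/2}$. The exponent $1/2$ cannot be improved, even for analytic data.*

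We do not treat common noise, the whole space, or $s\le d/2+1$.

### 1.4 Method

The proof in [8] regularizes $U$ by one sup-convolution in $H^{-s}$. We use a family of sup-convolutions $W_\Psi$, tilted by linear functionals $\Psi$ of the Fourier modes below a frequency $K$. We then take their soft minimum

$$W=-\lambda^{-1}\log\int e^{-\lambda W_\Psi}\,\pi(d\Psi),$$

where $\lambda$ is of order $N$ and $\pi$ is Gaussian.

Uniform convexity of $H$ absorbs the large second derivatives created by the soft minimum. Each $W_\Psi$ is a poor subsolution of the $N$-particle equation. However, the main part of its error is a derivative in $\Psi$, so integration by parts reduces the average error to $K^{d+2}/N$. The high modes cost $K^{-2s-2}$, and balancing the two terms gives $\gamma$.

The soft minimum is the exponential-weights device of online learning [11]. Approximation by a low-complexity family of linear tilts is a theme of nonlinear large deviations [12]. The same frequency balance, with $s=d=1$, produces the exponent $4/7$ in [7] by a different argument.

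## 2. Preliminaries

**Notation.** Test vectors are pairs $\Phi=(q,\phi)$, with $q\in\mathbb R^{d_0}$ and $\phi$ a function on $\mathbb T^d$. They act on $Z=(\eta,z)$ by $\langle\Phi,Z\rangle=q\cdot\eta+\int\phi\,dz$.

Let $(e_j)$ be the orthonormal basis of $\mathbb R^{d_0}\times L^2$ made of the standard basis of $\mathbb R^{d_0}$ and the functions $1$, $\sqrt2\cos k\cdot x$, $\sqrt2\sin k\cdot x$. Put $\omega_j=(1+|k|^2)^{1/2}$ for a Fourier mode of frequency $k$, and $\omega_j=1$ for a leader coordinate. Define

$$(\Phi,\Phi')_\sigma=\sum_j\omega_j^{2\sigma}\Phi_j\Phi_j',\qquad \|\Phi\|_\sigma^2=(\Phi,\Phi)_\sigma,\qquad \Lambda e_j=\omega_j^2e_j.$$

Let $P_K$ be the projection onto $E_K=\operatorname{span}\{e_j:\omega_j\le K\}$, and $Q_K=I-P_K$. For $K\ge1$ we have $\dim E_K\le CK^d$. Also $\sum_j\omega_j^{2-2s}<\infty$.

For $\sigma>d/2$ we use the embedding $H^\sigma\subset C^0$ and the Moser estimates [13, Ch. 13]:

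$$\|fg\|_\sigma\le C(\|f\|_\infty\|g\|_\sigma+\|f\|_\sigma\|g\|_\infty),\qquad \|\Xi(\cdot,f)\|_\sigma\le C(\|f\|_\infty)(1+\|f\|_\sigma),\tag{2.1}$$

where $\Xi$ is any fixed smooth function.

**Supergradients.** Let $f$ be $M$-Lipschitz and $M$-semiconcave on a convex subset of a Hilbert space. At each point $\xi$ there is a linear functional $p$ of norm at most $M$ with

$$f(\xi')\le f(\xi)+\langle p,\xi'-\xi\rangle+\tfrac M2|\xi'-\xi|^2\quad\text{for all }\xi'.\tag{2.2}$$

Indeed, Hahn–Banach gives an affine function between the concave function $f-\frac M2|\cdot-\xi|^2$ and the continuous convex function $f(\xi)+M|\cdot-\xi|$. We call $p$ a supergradient.

**The interaction.** Define $\mathcal B(\xi)$ by

$$\langle\Phi,\mathcal B(\xi)\rangle=q\cdot b_0(\xi)+\int\nabla\phi\cdot b(\cdot,\xi)\,dm.$$

Let $\mathcal M_\xi\Phi$ be the derivative of this expression in $\xi$, viewed as a test vector.

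**Lemma 1.** *For $\sigma>d/2$, $\xi,\xi'\in\mathcal X$ and $Z=\xi'-\xi$, we have $\|\mathcal M_\xi\Phi\|_\sigma\le C_\sigma\|\Phi\|_{\sigma+1}$ and*

$$\big|\langle\Phi,\mathcal B(\xi')-\mathcal B(\xi)\rangle-\langle\mathcal M_\xi\Phi,Z\rangle\big|\le C\|\Phi\|_{s+1}\|Z\|_{-s}\|Z\|_{-s-1}.$$

*Proof.* The leader component of $\mathcal M_\xi\Phi$ is bounded by $C(|q|+\|\nabla\phi\|_\infty)$. Its function component is

$$q\cdot\beta_0(y,\cdot)+b(\cdot,\xi)\cdot\nabla\phi+\int\nabla\phi(x)\cdot\beta(y,x,\cdot)\,m(dx).$$

This gives the first bound.

For the second, differentiate twice along the segment from $\xi$ to $\xi'$. Each resulting term is bilinear in $Z=(\eta,z)$. At most one of its two factors is integrated against $\nabla\phi(x)$, and that pairing is bounded using $\|\nabla\phi\|_s\|z\|_{-s}$. Every other factor is either $\eta$, or $z$ integrated in $x'$ against a smooth kernel. Such a factor is controlled by any negative norm of $Z$. ∎

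**Lemma 2.** *Let $b_t(x)$ be continuous, with bounded $x$-derivatives of all orders. Let $f\in L^2(t_0,T;H^s)$ and $g\in H^s$. Then*

$$-\partial_tv-\Delta v-b_t\cdot\nabla v+H(x,\nabla v)=f,\qquad v_T=g,$$

*has a solution with $\sup_t\|v_t\|_s^2+\int\|v_t\|_{s+1}^2dt\le C$. The constant depends on $b,f,g$ only through the stated bounds. Every finite-energy solution of $\partial_tm=\Delta m-\operatorname{div}((b+\alpha)m)$ satisfies*

$$\iint(L(x,\alpha)+f)\,dm\,dt+\langle g,m_T\rangle\ge\langle v_{t_0},m_{t_0}\rangle,\tag{2.3}$$

*with equality if and only if $\alpha=-D_pH(x,\nabla v)$ holds $dm\,dt$-a.e.*

*Proof.* For smooth data, the maximum principle applied to the derivatives of $v$ gives

$$\|\nabla v_t\|_\infty\le C\|\nabla g\|_\infty+C\int_t^T(1+\|\nabla v\|_\infty+\|\nabla f\|_\infty).$$

So $\nabla v$ is bounded, and the classical solution exists on $[t_0,T]$. The $H^s$ energy estimate and (2.1) with $\sigma=s-1$ give

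$$-\tfrac d{dt}\|v\|_s^2+\|v\|_{s+1}^2\le C\|v\|_s^2+C\|f+b\cdot\nabla v-H(\cdot,\nabla v)\|_{s-1}^2\le C(1+\|v\|_s^2+\|f\|_s^2).$$

Grönwall's lemma and approximation of the data give a solution in $L^2_tH^{s+1}\cap H^1_tH^{s-1}\subset C_tH^s$.

Now test the equation for $m$ against spatial mollifications of $v$. We can pass to the limit because $\nabla v$ is continuous and $(\partial_t+\Delta)v\in L^2_tC^0_x$. The difference of the two sides of (2.3) is then

$$\iint[L(x,\alpha)+\alpha\cdot\nabla v+H(x,\nabla v)]\,dm\,dt.$$

Legendre duality finishes the proof. ∎

## 3. Regularity of $U$ and the first inequality

This section adapts the regularity theory of [8] to leaders and interactions. It also records a gain of one derivative before the terminal time, which the sharp exponent requires.

**Lemma 3.** *There is $M_0$ such that, for every $(t_0,\xi_0)$ and every fixed $u$, the mean field infimum over $(m,\alpha)$ is attained with $\alpha$ in*

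$$\mathcal A=\{\alpha:\|\alpha\|_\infty+\|\alpha\|_{L^2_tH^s}\le M_0\}.$$

*Proof.* Use the variables $m$ and $\nu=(b+\alpha)m$. They satisfy the linear constraint $\partial_tm=\Delta m-\operatorname{div}\nu$, and $m$ determines $y$ through its ODE. For a fixed continuous field $b$, the functional

$$\mathcal I(m,\nu;b)=\iint L\Big(x,\frac{d\nu}{dm}-b\Big)dm\,dt$$

is convex and weakly lower semicontinuous in $(m,\nu)$. By (A2), $L\ge|a|^2/C-C$, $|D_aL|\le C(1+|a|)$ and $|D^2_{aa}L|\le C$.

Comparison with $\alpha=0$ gives $\iint|\alpha|^2dm\,dt\le C$ along a minimizing sequence. Hence the curves $m$ are equicontinuous and the fluxes $\nu$ are bounded measures. Along a subsequence, $\xi_t$ and $b(\cdot,\xi_t)$ converge uniformly and $\nu$ converges weakly. So a minimizer $(m,\nu)$ exists, with the same energy bound. Put $b_t=b(\cdot,\xi_t)$.

Take another admissible pair $(m',\nu')$, and perturb the minimizer to $(1-\epsilon)(m,\nu)+\epsilon(m',\nu')$. Write $z=m'-m$. Uniformly up to $O(\epsilon^2)$, the leaders and the drift change by $\epsilon\eta_t$ and $\epsilon b'_t$, where

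$$\eta_t=\int_{t_0}^tR_{t,\tau}\langle\beta_0(y_\tau,\cdot),z_\tau\rangle\,d\tau,\qquad b'_t(x)=D_yb(x,\xi_t)\eta_t+\langle\beta(y_t,x,\cdot),z_t\rangle.$$

Here $R_{t,\tau}$ is the bounded propagator of the linearized ODE.

Choose supergradients $p_t$ of $F$ at $\xi_t$, measurably in $t$, and a supergradient $p^G$ of $G$ at $\xi_T$. As $\epsilon\downarrow0$, minimality, convexity of $\mathcal I$ and (2.2) give

$$0\le\mathcal I(m',\nu';b)-\mathcal I(m,\nu;b)-\iint D_aL(x,\alpha)\cdot b'\,dm\,dt+\int\langle p_t,(\eta_t,z_t)\rangle dt+\langle p^G,(\eta_T,z_T)\rangle.$$

By Fubini, the last three terms equal $\int\langle f_t,z_t\rangle dt+\langle g,z_T\rangle$. Here $f$ and $g$ do not depend on $(m',\nu')$, and

$$\|f_t\|_s\le C\Big(1+\int|\alpha_t|\,dm_t\Big),\qquad\|g\|_s\le C.$$

Thus $f$ is bounded in $L^2_tH^s$, and $(m,\alpha)$ minimizes the left side of (2.3). Equality in (2.3) is attainable, so $\alpha=-D_pH(x,\nabla v)$ a.e. This field belongs to $\mathcal A$ for a suitable $M_0$, by Lemma 2 and (2.1). ∎

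A field in $\mathcal A$ is Lipschitz in $x$, with Lipschitz constant in $L^2_t$. So (1.1) has a solution by the usual McKean–Vlasov fixed point argument. It is unique by the next lemma.

Define the time-dependent Hilbert norm

$$|Z|_t^2=\sum_ja_j(t)Z_j^2,\qquad a_j(t)=\omega_j^{-2s}\big(\omega_j^{-2}+e^{-(T-t)\omega_j^2}\big).$$

It satisfies $\|Z\|_{-s-1}\le|Z|_t\le\sqrt2\|Z\|_{-s}$ and $|Z|_T\ge\|Z\|_{-s}$.

**Lemma 4.** *Fix $\alpha\in\mathcal A$ and $u$, and let $\xi$ solve (1.1). Let $\xi'$ be one of the following:*

* *another solution with the same controls and a bounded, possibly random, initial state, in which case set $\epsilon=0$;*
* *the particle state $\xi^N$ under $u$ and $\alpha^i_t=\alpha_t(X^i_t)$, in which case set $\epsilon=1/N$.*

*Put $Z=\xi'-\xi$ and $\delta=\mathbb E|Z_{t_0}|_{t_0}^2+\epsilon$. Then, even if $u$ is random and adapted,*

$$\sup_t\mathbb E|Z_t|_t^2+\int_{t_0}^T\mathbb E\|Z_t\|_{-s}^2dt\le C\delta.\tag{3.1}$$

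*If $u$ and $\xi$ are deterministic and $\mathbb EZ_{t_0}=0$, then also*

$$\sup_t|\mathbb EZ_t|_t^2+\int_{t_0}^T\|\mathbb EZ_t\|_{-s}^2dt\le C\delta^2.\tag{3.2}$$

*Proof.* Consider first an equation of the form

$$dZ_j=\big[(1-\omega_j^2)Z_j+\langle\mathcal T_te_j,Z\rangle+\rho_j\big]dt+dM_j,\tag{3.3}$$

where the $Z_j$ are uniformly bounded, the martingales satisfy $d\langle M_j\rangle\le4\epsilon\omega_j^2dt$, and

$$\|\mathcal T_t\Phi\|_s\le C\|\Phi\|_{s+1}+C\|\alpha_t\|_s\|\Phi\|_s.\tag{3.4}$$

For $A\ge1$ let $\tilde a_j=\omega_j^{-2s}(A\omega_j^{-2}+e^{-(T-t)\omega_j^2})$, and set

$$\mathsf E=\sum\tilde a_jZ_j^2,\qquad\mathsf D=\sum\omega_j^2\tilde a_jZ_j^2,\qquad\chi=\sum\tilde a_jZ_je_j.$$

Then $\partial_t\tilde a_j\le\omega_j^2\tilde a_j$, $\sum\omega_j^2\tilde a_j\le CA$, and

$$\|\chi\|_{s+1}^2\le A\mathsf E+\mathsf D,\qquad\|\chi\|_s^2\le2A\mathsf E,\qquad\|Z\|_{-s}^2\le\mathsf D/A.$$

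By Itô's formula, the drift of $\mathsf E$ is at most

$$-\mathsf D+2\mathsf E+2\langle\mathcal T_t\chi,Z\rangle+2\langle\chi,\rho\rangle+CA\epsilon.$$

By (3.4), $|\langle\mathcal T_t\chi,Z\rangle|\le CA^{-1/2}\mathsf D+C(1+\|\alpha_t\|_s)\sqrt{\mathsf E\mathsf D}$. Fix $A$ large. The drift is then at most

$$-\tfrac12\mathsf D+C(1+\|\alpha_t\|_s^2)\mathsf E+C\|\rho\|_{-s-1}^2+C\epsilon.$$

By Grönwall's lemma, the left side of (3.1) is bounded by

$$C\Big(\mathbb E|Z_{t_0}|^2_{t_0}+\epsilon+\int\mathbb E\|\rho\|_{-s-1}^2dt\Big).\tag{3.5}$$

The difference $Z=\xi'-\xi$ satisfies (3.3) with $\rho=0$ and

$$\mathcal T_t\Phi=(0,\alpha_t\cdot\nabla\phi)+\int_0^1\mathcal M_{\xi_t+\theta Z_t}\Phi\,d\theta.$$

Condition (3.4) holds by (2.1) and Lemma 1. This proves (3.1).

For (3.2), use the deterministic operator $\mathcal T_t\Phi=(0,\alpha_t\cdot\nabla\phi)+\mathcal M_{\xi_t}\Phi$ instead. By Lemma 1 the remainder satisfies $\|\rho\|_{-s-1}\le C\|Z\|_{-s}\|Z\|_{-s-1}$. Now $\mathbb EZ$ solves (3.3) with forcing $\mathbb E\rho$, no martingale, and zero initial value. Moreover, by (3.1),

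$$\int\|\mathbb E\rho\|^2_{-s-1}dt\le C\sup_t\mathbb E\|Z_t\|^2_{-s-1}\int\mathbb E\|Z_t\|_{-s}^2dt\le C\delta^2.$$

So (3.5) gives (3.2). ∎

**Proposition 5.** *$U$ is continuous. There is $M$ such that, for every $t$, $U(t,\cdot)$ is $M$-Lipschitz and $M$-semiconcave for $|\cdot|_t$. Moreover $V^N(t,y,\mathbf x)\le U(t,y,m^N_{\mathbf x})+C/N$.*

*Proof.* By Lemma 3, $U$ is the infimum of the cost over deterministic $u$ and $\alpha\in\mathcal A$. Fix such controls, and let $J,J'$ be the costs along $\xi,\xi'$ in Lemma 4. By (2.1), $L(\cdot,\alpha)$ is bounded in $L^2_tH^s$.

For two deterministic solutions, (3.1) gives $|J'-J|\le C|Z_{t_0}|_{t_0}$. This is the Lipschitz bound. The drift is bounded and $H^s\subset C^1$, so $\|\xi_t-\xi_{t_0}\|_{-s}\le C\sqrt{t-t_0}$. Continuity in time follows.

If $\mathbb EZ_{t_0}=0$, then (2.2), (3.1) and (3.2) give

$$\mathbb EJ'-J\le C\Big(\|\mathbb EZ\|_{L^2_tH^{-s}}+\|\mathbb EZ_T\|_{-s}+\mathbb E\|Z\|^2_{L^2_tH^{-s}}+\mathbb E\|Z_T\|^2_{-s}\Big)\le C\delta.$$

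Taking a two-valued $\xi'_{t_0}$ with mean $\xi_{t_0}$ gives semiconcavity. Taking $\xi'=\xi^N$ with $Z_{t_0}=0$ gives the last claim. ∎

## 4. The second inequality of Theorem 1

### 4.1 Parameters

Set

$$K=N^{1/(2s+d+4)},\qquad\kappa=N^{-\gamma}=K^{-2s-2}=\frac{K^{d+2}}N,\qquad\lambda=\frac{c_0N}2.$$

Write $P=P_K$, $Q=Q_K$ and $n=\dim E_K$. Fix $r$ with $d/2<r<\min\{d/2+1,\,s-1\}$.

A constant $A\ge1$ will be chosen in Lemma 7. **Until then, all constants are independent of $A$**, as well as of $N$, $t$ and $\xi$. Since $U$ and $V^N$ are uniformly bounded, we may assume that $N$ is large depending on $A$. In particular we assume $K^2\ge A$ and $K^{2r}\ge\max\{2,4M\}$.

Define

$$w_j(t)=\begin{cases}(K/\omega_j)^{2r},&\omega_j\le K,\\ \kappa^{-1}\omega_j^{-2s}\big(A\omega_j^{-2}+e^{-(T-t)K^2}\big),&\omega_j>K,\end{cases}\qquad\vartheta(t)=1+K^2e^{-(T-t)K^2}.$$

Note that $\int_0^T\vartheta\le T+1$. Since $2r<d+2<2s$,

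$$0\le\dot w_j\le\omega_j^2w_j,\qquad\frac1N\sum_j\omega_j^2w_j\le CA\vartheta\kappa.\tag{4.1}$$

For a difference $Z$ of two states, put

$$\mathcal E=\mathcal E_t(Z)=\sum w_jZ_j^2,\qquad\mathcal D=\sum\omega_j^2w_jZ_j^2,\qquad\zeta=\sum w_jZ_je_j.$$

The sums are finite because the coefficients of a measure are bounded. On high modes $w_j\ge a_j/\kappa$, and on low modes $w_j\ge\max\{1,K^{2r}a_j/2\}$. Comparing coefficients gives

$$|Z|_t^2\le2K^{-2r}\mathcal E,\qquad\|PZ\|_{-r}^2\le K^{-2r}\mathcal E,\qquad\|QZ\|_{-s}^2\le\kappa\mathcal D/A.\tag{4.2}$$

On all modes, $w_j\omega_j^{2s}\le2/\kappa$ and $w_j\omega_j^{2r}\le A\vartheta K^{2r}$. Hence

$$\kappa\|\zeta\|_s^2\le2\mathcal E,\qquad\kappa\|\zeta\|_{s+1}^2\le2\mathcal D,\qquad\|\zeta\|_{r+1}^2\le A\vartheta K^{2r}\mathcal D.\tag{4.3}$$

### 4.2 The soft minimum of tilted sup-convolutions

For $\Psi\in E_K$ let

$$W_\Psi(t,\xi)=\max_{\bar\xi\in\mathcal X}\Big\{U(t,\bar\xi)+\langle\Psi,\xi-\bar\xi\rangle-\tfrac12\mathcal E_t(\xi-\bar\xi)\Big\}.\tag{4.4}$$

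The maximum exists because $\mathcal P(\mathbb T^d)$ is compact and the penalty is coercive in the leader variable.

Let $\pi$ be the Gaussian probability on $E_K$ with density proportional to $\exp(-\frac12\lambda\kappa\|\Psi\|_s^2)$. Define

$$W(t,\xi)=-\frac1\lambda\log\int e^{-\lambda W_\Psi(t,\xi)}\pi(d\Psi).$$

Each $W_\Psi$ is continuous, periodic in $y$, and at least $U$. So $W$ has the same three properties.

Fix $(t,\xi)$. By Proposition 5 and (4.2), the function $U(t,\cdot)-\frac14\mathcal E_t(\xi-\cdot)$ is concave. Hence the maximizer $\bar\xi=\bar\xi(\Psi)$ in (4.4) is unique, and the objective at any other point $\xi'$ is smaller by at least $\frac14\mathcal E_t(\xi'-\bar\xi)$.

From now on $Z=\xi-\bar\xi(\Psi)$, and $\mathcal E,\mathcal D,\zeta$ are evaluated at this $Z$. Taking $\xi'=\xi$ gives

$$W_\Psi(t,\xi)\ge U(t,\xi)+\tfrac14\mathcal E.\tag{4.5}$$

Comparing the maximizers for two tilts gives $\frac12\mathcal E_t(Z-Z')\le\langle\Psi-\Psi',Z-Z'\rangle$. Thus $Z$ is Lipschitz in $\Psi$ for the norm $\mathcal E_t^{1/2}$. It follows that $W_\Psi$ is $C^1$ in $\Psi$, with

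$$\partial_{\Psi_j}W_\Psi=Z_j\qquad(\omega_j\le K).\tag{4.6}$$

Define the Gibbs probability measure $\mathbb G$ and two functions of $\Psi$ by

$$\mathbb G(d\Psi)=e^{-\lambda(W_\Psi-W)(t,\xi)}\pi(d\Psi),\qquad\Phi=(q,\phi)=\Psi-\zeta,\qquad S=\|\Psi\|_s^2+\mathcal E/\kappa.$$

We write $\mathbb G[\cdot]$ for expectation under $\mathbb G$. By (4.3), $\phi\in H^{s+1}\subset C^2$ and $\|\Phi\|_s\le3\sqrt S$.

**Lemma 6.** *There are constants $C_1$ and $R$ such that*

$$U\le W\le U+C_1\kappa,\qquad\mathbb G\big[(1+S)^2\mathbf 1_{S>R}\big]\le Ce^{-\lambda\kappa}.$$

*Proof.* Let $p$ be a supergradient of $U(t,\cdot)$ at $\xi$ for the norm $|\cdot|_t$. Then $\sum p_j^2/a_j\le M^2$, so $\|p\|_s^2\le2M^2$. By (2.2) and (4.2),

$$W_\Psi-U\le\sup_{Z'}\big\{\langle\Psi-p,Z'\rangle-\tfrac14\mathcal E_t(Z')\big\}\le\sum_j\frac{(\Psi_j-p_j)^2}{w_j}\le\|\Psi-Pp\|_s^2+M^2\kappa.$$

An explicit Gaussian integral now gives

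$$W-U\le M^2\kappa+\frac{\|Pp\|_s^2}{1+2/\kappa}+\frac n{2\lambda}\log\Big(1+\frac2\kappa\Big)\le C_1\kappa.$$

The last step uses $n\log(1+2/\kappa)\le CK^{d+2}$.

Together with (4.5), this shows $d\mathbb G/d\pi\le e^{C_1\lambda\kappa-\lambda\mathcal E/4}$. Therefore

$$\mathbb G[e^{\lambda\kappa S/4}]\le e^{C_1\lambda\kappa}\int e^{\lambda\kappa\|\Psi\|_s^2/4}d\pi=e^{C_1\lambda\kappa}2^{n/2}\le e^{C_2\lambda\kappa}.$$

For large $N$ we have $\lambda\kappa\ge1$, so $(1+S)^2\mathbf 1_{S>R}\le Ce^{\lambda\kappa(S/4-R/8)}$. Take $R=8(C_2+1)$. ∎

### 4.3 The averaged error

Let $h(q)=\max_{u\in\mathsf U}\{-u\cdot q-\ell(u)\}$, which is convex. The Hamiltonian of the limit problem is

$$\mathcal H(\xi,\Phi)=\int\big(-\Delta\phi+H(\cdot,\nabla\phi)\big)dm-\langle\Phi,\mathcal B(\xi)\rangle+h(q)-F(\xi).$$

The next lemma is the main estimate.

**Lemma 7.** *One can fix $A$ so that, for all large $N$ and all $(t,\xi)$,*

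$$\mathbb G\Big[\mathcal H(\xi,\Phi)-\mathcal H(\bar\xi,\Phi)+\tfrac12\mathcal D\Big]\le CA\,\vartheta(t)\,\kappa.$$

*Proof.* **Step 1: expansion.** Let $p^F$ be a supergradient of $F$ at $\xi$. It does not depend on $\Psi$, and $\|p^F\|_s\le C_0$. For a test vector $\Phi'=(q',\phi')$ define

$$\mathcal N(\Phi')=(0,H(\cdot,\nabla\phi'))-\mathcal M_\xi\Phi'-\Phi'-p^F.$$

By Lemma 1 and (2.2),

$$\mathcal H(\xi,\Phi)-\mathcal H(\bar\xi,\Phi)\le\langle\Lambda\Phi+\mathcal N(\Phi),Z\rangle+\mathcal R,$$

where

$$\mathcal R=C\|\Phi\|_{s+1}\|Z\|_{-s}\|Z\|_{-s-1}+C\|Z\|_{-s}^2.$$

Let $\Theta(\Psi)=\Lambda\Psi+P\mathcal N(\Psi)$, a smooth vector field on $E_K$. Since $\langle\Lambda\zeta,Z\rangle=\mathcal D$,

$$\langle\Lambda\Phi+\mathcal N(\Phi),Z\rangle=-\mathcal D+\langle\Theta(\Psi),Z\rangle+\langle\mathcal N(\Phi)-P\mathcal N(\Psi),Z\rangle.$$

**Step 2: integration by parts in the tilt.** The Lebesgue density of $\mathbb G$ is proportional to $\exp(-\lambda[W_\Psi+\frac\kappa2\|\Psi\|_s^2])$. It has Gaussian decay, while $\Theta$, $\operatorname{div}\Theta$ and $PZ$ grow polynomially. So (4.6) gives

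$$\mathbb G[\langle\Theta(\Psi),Z\rangle]=\mathbb G\big[\lambda^{-1}\operatorname{div}\Theta(\Psi)-\kappa(\Theta(\Psi),\Psi)_s\big].$$

The expectation in the lemma is therefore at most $\mathbb G[I]$, where

$$\begin{aligned}I={}&-\tfrac12\mathcal D-\kappa\|\Psi\|_{s+1}^2+\lambda^{-1}\operatorname{div}\Theta-\kappa(P\mathcal N(\Psi),\Psi)_s\\&+\langle\mathcal N(\Phi)-\mathcal N(\Psi),PZ\rangle+\langle\mathcal N(\Phi),QZ\rangle+\mathcal R.\end{aligned}$$

**Step 3: the set $\{S\le R\}$.** Here $\mathcal E\le R\kappa$, and both $\Psi$ and $\Phi$ lie in the ball $\|\cdot\|_s\le3\sqrt R$. Recall that $H^r$ is an algebra and $r<s-1$. For $\Phi',\Phi''$ in this ball, (2.1) and Lemma 1 give

$$\|\mathcal N(\Phi')\|_s\le C(1+\|\Phi'\|_{s+1}),\qquad\|\mathcal N(\Phi')-\mathcal N(\Phi'')\|_r\le C\|\Phi'-\Phi''\|_{r+1}.\tag{4.7}$$

Put $\Gamma=\mathcal D+\kappa\|\Psi\|_{s+1}^2$. The first two terms of $I$ sum to at most $-\Gamma/2$. By (4.3), $\kappa\|\Phi\|_{s+1}^2\le4\Gamma$. We bound the other five terms in order.

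(i) By (4.7), $|\langle\partial_{\Psi_j}\mathcal N(\Psi),e_j\rangle|\le C\|e_j\|_{r+1}\|e_j\|_{-r}=C\omega_j$. Hence

$$\lambda^{-1}\operatorname{div}\Theta\le\lambda^{-1}\sum_{\omega_j\le K}(\omega_j^2+C\omega_j)\le CK^{d+2}/N=C\kappa.$$

(ii) By (4.7),

$$\kappa|(P\mathcal N(\Psi),\Psi)_s|\le C\kappa(1+\|\Psi\|_{s+1})\le C\kappa+C\sqrt{\kappa\Gamma}.$$

(iii) By (4.7), (4.2) and (4.3),

$$|\langle\mathcal N(\Phi)-\mathcal N(\Psi),PZ\rangle|\le C\|\zeta\|_{r+1}\|PZ\|_{-r}\le C\sqrt{A\vartheta\,\mathcal D\,\mathcal E}\le C\sqrt{A\vartheta\kappa\Gamma}.$$

(iv) By (4.7) and (4.2),

$$|\langle\mathcal N(\Phi),QZ\rangle|\le C(1+\|\Phi\|_{s+1})\sqrt{\kappa\mathcal D/A}\le C\sqrt{\kappa\Gamma}+CA^{-1/2}\Gamma.$$

(v) By (4.2), $\|Z\|^2_{-s-1}\le R\kappa$ and $\|Z\|_{-s}^2\le R\kappa+\kappa\Gamma$. So

$$\mathcal R\le C\kappa+C\sqrt{\kappa\Gamma}+C\sqrt\kappa\,\Gamma.$$

Adding these bounds,

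$$I\le\big(-\tfrac12+CA^{-1/2}+C\sqrt\kappa\big)\Gamma+C\sqrt{A\vartheta\kappa\Gamma}+C\kappa.$$

The constant $C$ does not depend on $A$. Fix $A$ with $CA^{-1/2}\le\frac18$, and take $N$ so large that $C\sqrt\kappa\le\frac18$. Young's inequality gives $I\le CA\vartheta\kappa$ on $\{S\le R\}$.

**Step 4: the set $\{S>R\}$.** Crude bounds suffice here. The Fourier coefficients of a difference of probability measures are at most $2\sqrt2$, so

$$\mathcal D\le\mathcal E+8\sum_j\omega_j^2w_j\le N^C(1+S).$$

By (4.2) and (4.3), the same type of bound holds for $\|\Psi\|_{s+1}^2$, $\|\Phi\|_{s+1}^2$ and $\|Z\|_{-s}^2$. By (A2) and Lemma 1, for all $\Phi'$ and all $\omega_j\le K$,

$$\|\mathcal N(\Phi')\|_\infty\le C(1+\|\Phi'\|_s^2),\qquad\|\partial_{\Psi_j}\mathcal N(\Psi)\|_\infty\le CK^s(1+\|\Psi\|_s).$$

Finally, $\|P\Phi'\|_s\le CK^s\|\Phi'\|_\infty$ and $|\langle\Phi',Z\rangle|\le C(1+\sqrt S)\|\Phi'\|_\infty$.

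Together these give $|I|\le N^C(1+S)^2$. By Lemma 6, and since $\lambda\kappa=c_0K^{d+2}/2$,

$$\mathbb G[|I|\mathbf 1_{S>R}]\le N^Ce^{-c_0K^{d+2}/2}\le\kappa$$

for large $N$. ∎

From now on $A$ is fixed, and constants may depend on it.

### 4.4 Comparison with $V^N$

For a function $\varphi(t,y,\mathbf x)$, and with $\xi=(y,m^N_{\mathbf x})$, let

$$\begin{aligned}\mathcal L_N\varphi={}&-\partial_t\varphi+\sum_i\Big[-\Delta_{x^i}\varphi-b(x^i,\xi)\cdot D_{x^i}\varphi+\tfrac1NH(x^i,ND_{x^i}\varphi)\Big]\\&-b_0(\xi)\cdot D_y\varphi+h(D_y\varphi)-F(\xi).\end{aligned}$$

We use a standard consequence of finite-dimensional dynamic programming [14]. The function $V^N$ is continuous. If $\varphi\in C^{1,2}$ and $V^N-\varphi$ has a local minimum, relative to times $t'\ge t$, at a point with $t<T$, then $\mathcal L_N\varphi\ge0$ at that point.

We regard $W$ as a function of $(t,y,\mathbf x)$ through $\xi=(y,m^N_{\mathbf x})$.

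**Lemma 8.** *Let $N$ be large. At each $(t,y,\mathbf x)$ with $t<T$, there is a $C^{1,2}$ function $\varphi$, defined nearby for times $t'\ge t$, that touches $W$ from below there and satisfies*

$$\mathcal L_N\varphi(t,y,\mathbf x)\le C_3\vartheta(t)\kappa.$$

*Proof.* **Step 1: a test function for each tilt.** Let $\bar\xi$ and $\Phi=(q,\phi)$ be associated with $(t,\xi,\Psi)$ as above. Run (1.1) from $(t,\bar\xi)$ with two time-independent controls: the $C^1$ field $\alpha=-D_pH(\cdot,\nabla\phi)$, and a maximizer $u$ in the definition of $h(q)$, chosen measurably in $\Psi$. Let $\bar\xi_{t'}$ be the trajectory and $c(t')$ its running cost on $[t,t']$. Define

$$\varphi_\Psi(t',\xi')=U(t,\bar\xi)-c(t')+\langle\Psi,\xi'-\bar\xi_{t'}\rangle-\tfrac12\mathcal E_{t'}(\xi'-\bar\xi_{t'}).$$

Concatenating controls gives $U(t,\bar\xi)-c(t')\le U(t',\bar\xi_{t'})$. Hence $\varphi_\Psi\le W_\Psi$, with equality at $(t,\xi)$.

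The $j$-th coefficient of $\bar\xi_{t'}$ is $C^1$ in $t'$, with derivative at most $C\omega_j^2(1+\|\alpha\|_\infty)$ in absolute value. Also $\sum_j\omega_j^2\sup_{t'}w_j(t')<\infty$. So $\varphi_\Psi$ is $C^{1,2}$ in the particle variables and can be differentiated term by term. At the contact point,

$$D_y\varphi_\Psi=q,\qquad ND_{x^i}\varphi_\Psi=\nabla\phi(x^i),$$

$$\sum_i\Delta_{x^i}\varphi_\Psi=\int\Delta\phi\,dm^N_{\mathbf x}-\frac1{N^2}\sum_{i,j}w_j|\nabla e_j(x^i)|^2.$$

By the choice of $\alpha$ and $u$,

$$\partial_t\varphi_\Psi=-\dot c(t)-\Big\langle\Phi,\frac{d\bar\xi_{t'}}{dt'}\Big|_{t'=t}\Big\rangle-\tfrac12\sum_j\dot w_jZ_j^2=\mathcal H(\bar\xi,\Phi)-\tfrac12\sum_j\dot w_jZ_j^2.$$

With (4.1), this gives at the contact point

$$\mathcal L_N\varphi_\Psi\le\mathcal H(\xi,\Phi)-\mathcal H(\bar\xi,\Phi)+\tfrac12\mathcal D+C\vartheta\kappa.\tag{4.8}$$

**Step 2: the soft minimum.** Put $\varphi=-\lambda^{-1}\log\int e^{-\lambda\varphi_\Psi}\pi(d\Psi)$.

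Since $Z$ is Lipschitz in $\Psi$, we have $\|\Phi\|_s\le C_N(1+\|\Psi\|_s)$. Near the contact point, the first two spatial derivatives of $\varphi_\Psi$ are therefore bounded by $C_N(1+\|\Psi\|_s)$, and its time derivative by $C_N(1+\|\Psi\|_s^2)$. For small $t'-t$, the Gaussian decay of $\pi$ justifies differentiation under the integral. So $\varphi$ is $C^{1,2}$ and touches $W$ from below.

At the contact point, each first derivative of $\varphi$ is the $\mathbb G$-average of the same derivative of $\varphi_\Psi$. Moreover,

$$-\Delta_{x^i}\varphi=-\mathbb G[\Delta_{x^i}\varphi_\Psi]+\lambda\,\mathbb G\big[|D_{x^i}\varphi_\Psi-D_{x^i}\varphi|^2\big].$$

Uniform convexity of $H$ gives

$$\tfrac1NH(x^i,ND_{x^i}\varphi)\le\mathbb G\big[\tfrac1NH(x^i,ND_{x^i}\varphi_\Psi)\big]-\tfrac{c_0N}2\,\mathbb G\big[|D_{x^i}\varphi_\Psi-D_{x^i}\varphi|^2\big].$$

The two variance terms cancel because $\lambda=c_0N/2$. Since $h$ is convex, we get $\mathcal L_N\varphi\le\mathbb G[\mathcal L_N\varphi_\Psi]$. Now apply (4.8) and Lemma 7. ∎

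**End of the proof of Theorem 1.** The function

$$W-V^N-2C_3\kappa\int_t^T\vartheta$$

is continuous and periodic, so it attains its maximum. Suppose this happens at a time $t<T$, and let $\varphi$ be given by Lemma 8. Then $V^N-(\varphi-2C_3\kappa\int_{t'}^T\vartheta)$ has a local minimum at that point relative to $t'\ge t$. This forces $\mathcal L_N\varphi\ge2C_3\vartheta(t)\kappa$, contradicting Lemma 8.

The maximum is therefore attained at $t=T$, where $V^N=G=U$. By Lemma 6, at every point,

$$U-V^N\le W-V^N\le C_1\kappa+2C_3(T+1)\kappa=CN^{-\gamma}.$$

The other inequality is in Proposition 5. ∎

## 5. Proof of Theorem 2

Let $\mathcal K=\{f:\|f\|_s\le1,\ \int f=0\}$. For a constant $c_*$ chosen below, define

$$F(m)=\min_{f\in\mathcal K}\big\{\langle f,m\rangle+c_*\|f\|_{-1}^2\big\}.$$

This function is concave and 1-Lipschitz for $\|\cdot\|_{-s}$. It rewards deviations from the uniform measure. We show that the particles collect this reward from their noise at no cost, while in the limit problem it is not worth the control effort.

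Let $\mathbf X$ consist of $N$ independent uniform points, and put $z=m^N_{\mathbf X}-1$. For nonconstant $e_j$ we have $\mathbb Ez_j^2=1/N$ and $\mathbb Ez_j^4\le3/N^2$. By Hölder's inequality, $\mathbb E|z_j|\ge(3N)^{-1/2}$.

**Step 1: a lower bound for $U$.** Given an admissible $(m,\alpha)$, choose minimizers $f_t\in\mathcal K$ for $F(m_t)$, measurably in $t$. Let $v$ be given by Lemma 2 with $b=0$ and $g=0$. Then $\|v_t\|_s\le M_1$, with $M_1$ independent of $c_*$. By (2.3), the cost of $(m,\alpha)$ is at least

$$\langle v_0,m_0\rangle+c_*\int_0^T\|f_t\|_{-1}^2dt.\tag{5.1}$$

Put $\tilde v=v-\int v$. We have $0\le H(x,\nabla v)\le\frac{C_0}2|\nabla v|^2\le C|\nabla v|$. Testing the equation against $\tilde v$ gives

$$-\tfrac12\tfrac d{dt}\|\tilde v\|_0^2+\|\nabla v\|_0^2\le C\big(\|f\|_{-1}+\|\tilde v\|_0\big)\|\nabla v\|_0.$$

Integrating the equation gives $\int v_0=-\iint H(x,\nabla v)\,dx\,dt$. By Grönwall's lemma,

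$$\|\tilde v_0\|_0^2+\Big|\int v_0\Big|\le C_4\int_0^T\|f_t\|_{-1}^2dt,$$

with $C_4$ independent of $c_*$.

Choose $c_*=C_4$. Then (5.1) is at least $\langle\tilde v_0,m_0-1\rangle+\|\tilde v_0\|_0^2$. Splitting at any frequency $K'\ge1$, we obtain

$$U(0,m^N_{\mathbf X})\ge-\tfrac14\|P_{K'}z\|_0^2-M_1\|Q_{K'}z\|_{-s}.$$

With $K'=N^{1/(2s+d)}$ this yields

$$\mathbb EU(0,m^N_{\mathbf X})\ge-C\frac{(K')^d}N-C\frac{(K')^{d/2-s}}{\sqrt N}\ge-CN^{-2s/(2s+d)}.\tag{5.2}$$

**Step 2: an upper bound for $V^N$.** Use the zero control. We have $L(x,0)=0$, and the particles remain independent and uniform. Hence $\mathbb EV^N(0,\mathbf X)\le T\,\mathbb EF(m^N_{\mathbf X})$.

Take $K,\kappa,P$ as in §4.1. For $0<\epsilon\le1$ let

$$f=-\epsilon\sqrt\kappa\,\frac{\Lambda Pz}{\|Pz\|_1},$$

with $f=0$ if $Pz=0$. Then $\|f\|_s\le\epsilon\sqrt\kappa K^{s+1}=\epsilon$, so $f\in\mathcal K$. Therefore

$$F(m^N_{\mathbf X})\le-\epsilon\sqrt\kappa\,\|Pz\|_1+c_*\epsilon^2\kappa.$$

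By Jensen's inequality, for large $N$,

$$\mathbb E\|Pz\|_1\ge\Big(\sum_{\omega_j\le K}\omega_j^2(\mathbb E|z_j|)^2\Big)^{1/2}\ge c\sqrt{K^{d+2}/N}=c\sqrt\kappa.$$

A small fixed $\epsilon$ gives $\mathbb EV^N(0,\mathbf X)\le-c'N^{-\gamma}$.

Finally, $2s/(2s+d)>\gamma$ because $2s>d$. Together with (5.2), this gives

$$\mathbb E\big[U(0,m^N_{\mathbf X})-V^N(0,\mathbf X)\big]\ge\tfrac{c'}2N^{-\gamma}$$

for large $N$. ∎

## 6. Proof of Theorem 3

The bound $V^N_{\rm sp}\le U_{\rm sp}+C/N$ follows from the proof of Proposition 5 with $\alpha=0$.

For the other bound, take any adapted leader control $u$ and solve (1.1) pathwise with this $u$ and $\alpha=0$. Each realization is admissible for the limit problem, so its cost is at least $U_{\rm sp}$. By (3.1) and the Lipschitz continuity of $F$ and $G$, its expected cost differs from the particle cost by at most $CN^{-1/2}$.

For optimality, take $d_0=1$, $\mathsf U=[-1,1]$, let $\beta,\beta_0,\ell,F$ vanish, and set

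$$G(y,m)=\sin y\int\cos x_1\,m(dx).$$

Start at time $0$ from $y=0$, with every follower having first coordinate $\pi/2$. Then $\int\cos x_1\,dm_t=0$ for all $t$, so $U_{\rm sp}=0$.

In the particle system let $\Sigma_t=\int\cos x_1\,dm^N_{\mathbf X_t}$. Then $\mathbb E[\Sigma_T\mid\mathcal F_{T/2}]=e^{-T/2}\Sigma_{T/2}$. Moreover, $\Sigma_{T/2}$ is an average of $N$ bounded, centered, nondegenerate i.i.d. variables, so $\mathbb E|\Sigma_{T/2}|\ge cN^{-1/2}$.

Use $u=0$ until time $T/2$, and $u=-\epsilon\operatorname{sign}\Sigma_{T/2}$ afterwards, with $\epsilon=\min\{1,1/T\}$. This gives

$$V^N_{\rm sp}\le-\sin(\epsilon T/2)\,e^{-T/2}\,\mathbb E|\Sigma_{T/2}|\le-c'N^{-1/2}.\qquad∎$$
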